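\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newenvironment{Pf}[1]
{\trivlist\item[]{\it #1\@. }}{\hspace*{\fill}$\Box$\endtrivlist}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\len}{\operatorname{length}}
\newcommand{\gr}{g_{\mathrm{round}}}
\newcommand{\gf}{g_{\mathrm{flat}}}

\begin{document}
\title{Dimension, diameter and the length of a shortest periodic geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 2$ we construct a smooth Riemannian metric on $S^n$, of diameter $d$, in which every periodic geodesic is longer than $\frac25(n+2)d$. So is every geodesic loop based at a certain point. Thus no diameter bound for the length of a shortest periodic geodesic holds uniformly in the dimension. We also show that the known bounds $2nd$ for geodesic loops and $(n+1)d$ for geodesic nets are optimal up to universal factors.
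\end{abstract}
\maketitle

\section{Main results.}

Every closed Riemannian manifold $M^n$ carries a nonconstant periodic geodesic. It is an old problem to estimate the length $l(M^n)$ of a shortest one by the size of the manifold. M. Gromov raised it for the volume in [G]. We are concerned with the version for the diameter $d$: is $l(M^n)\leq c(n)d$, and how large must $c(n)$ be? If $M^n$ is not simply connected, then $l(M^n)\leq 2d$. Round spheres satisfy $l=2d$. For Riemannian $2$-spheres C. B. Croke proved that $l\leq 9d$ ([Cr]), and A. Nabutovsky and R. Rotman and, independently, S. Sabourau lowered this to $4d$ ([NR1], [S]).

For simply connected manifolds of higher dimension the published bounds involve curvature (see, for example, [NR2], [WZ]). In particular, Rotman proved that $l(M^n)\leq 8\pi(n-1)$ if $Ric\geq n-1$ ([R3]), and H.-B. Rademacher improved this to $n\pi$ ([Ra]). Curvature-free bounds are known for related objects. There is a geodesic loop of length at most $2nd$ at every point ([R2]). There is a stationary geodesic net with at most $n+1$ edges and of length at most $(n+1)d$ ([R1]). Any two points are joined by $k$ geodesics of length at most $4nk^2d$ ([NR3]).

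All the explicit bounds in the last paragraph are linear in $n$. The known examples did not indicate whether any dependence on $n$ is needed. F. Balacheff, C. B. Croke and M. Katz disproved the conjectured inequality $l\leq 2d$ by means of Zoll metrics close to the round metric on $S^2$ ([BCK]). We know of no earlier example, in any dimension, in which $l/d$ is substantially larger than $2$. The small diameter metrics of [FK] and [L] make sweep-outs long, but they do not make all periodic geodesics long.

We will show that the dependence on the dimension is real.

\begin{Thm}\label{main}
For every $n\geq 2$ there exist a smooth Riemannian metric on $S^n$, of diameter $d$, and a point $p\in S^n$ such that

\noindent (1) every nonconstant periodic geodesic is longer than $\frac25(n+2)d$;

\noindent (2) every nonconstant geodesic loop based at $p$ is longer than $\frac25(n+2)d$.
\end{Thm}

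Hence $c(n)\geq\frac25(n+2)$, and the best constant in the loop estimate of [R2] lies between $\frac25(n+2)$ and $2n$.

By a {\it geodesic net} we mean a map $\gamma:\Gamma\longrightarrow M^n$ of a finite connected graph with at least one edge, whose restriction to each edge is a unit speed geodesic of positive length. Loops and multiple edges are allowed, and multiplicities are represented by multiple edges. A vertex is {\it balanced} if the unit tangent vectors of the edges leaving it add up to zero. A net is {\it stationary} if all its vertices are balanced.

\begin{Thm}\label{nets}
Given $N\geq 1$, one can choose the metric in Theorem~\ref{main} so that, in addition, every stationary geodesic net with at most $N$ edges is longer than $\frac15(n+2)d$.
\end{Thm}

With $N=n+1$ this shows that the estimate of [R1] is optimal up to a factor of $5$.

Let $\Omega_pM^n$ be the space of piecewise differentiable loops based at $p$, and let $\Omega^L_pM^n$ consist of those of length at most $L$.

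\begin{Thm}\label{loopspace}
Let the metric and the point $p$ be as in Theorem~\ref{main}, and let $L=\frac25(n+2)d$. Then

\noindent (1) every point sufficiently close to $p$ is joined to $p$ by only one geodesic of length at most $L$;

\noindent (2) some map $S^{n-1}\longrightarrow\Omega_pS^n$ is not homotopic to a map into $\Omega^L_pS^n$.
\end{Thm}

By (1), the length of the second geodesic between two points cannot be bounded by the diameter alone.

Part (2) shows that the main tool of [R3] has the optimal order of growth. The case of [R3, Theorem 2.1] that is applied to positive Ricci curvature is the following. Suppose that $d\leq a$ and that no geodesic loop of index zero at $p$ has length in $(a,3a]$. Then every $m$-sphere in $\Omega_pM^n$ can be deformed into $\Omega_p^{8ma+\upsilon}M^n$, for any $\upsilon>0$. For $n\geq 6$ our metrics satisfy this hypothesis with $a=d$. So for $m=n-1\geq5$ the coefficient $8m$ cannot be replaced by $\frac25(m+3)$.

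\medskip
\noindent{\bf Remark.} Two questions are not settled here. We do not decide whether $c(n)$ is finite for a fixed $n\geq 3$. Nor do we decide whether $Ric\geq n-1$ implies a bound on $l(M^n)$ that is independent of $n$, since our metrics have no uniform lower curvature bound. Theorem~\ref{main} shows that a proof of such a bound would have to use more than the diameter estimate and the absence of index zero loops in a bounded range of lengths.

\section{Main Ideas}

We exclude geodesics by the classical method of expanding vector fields (compare [BO]). If $X$ is a vector field, then along each edge of a geodesic net
\begin{equation}\label{fv}
\frac{d}{ds}\,g(X,\gamma')=g(\nabla_{\gamma'}X,\gamma').
\end{equation}
When this is integrated over a part of the net, the boundary terms at balanced vertices cancel. In particular, the right-hand side cannot be everywhere positive on a stationary net.

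The construction has three ingredients.

\noindent (1) On the boundary of a Euclidean $(n+1)$-simplex, the dilation from a vertex stretches every curve that avoids the opposite facet. Therefore a periodic geodesic has to meet all $n+2$ facets. (A related principle for billiards appears in [BB].) This alone does not make it long, because $n+1$ facets meet at each vertex.

\noindent (2) We make the facets tiny and make it costly to pass from one to another. Take the hypersurface at a very large distance $R$ from a regular simplex with edge $\sqrt2$. It consists of $n+2$ huge spherical cells, separated by gaps of width $\sqrt 2$. We shrink each cell to a tiny flat simplex and leave the gaps unchanged. Every point is close to a cell and any two cells are adjacent, so the diameter is bounded independently of $n$. But a closed curve through all the cells has length at least $\sqrt2(n+2)$.

\noindent (3) In a cell the scale of the metric grows like the power $-\frac12$ of the distance to the boundary, as in conformal Grushin metrics ([Ro]). This growth is slow enough for the cell to be small and for the dilations to remain expanding. In the gaps they need not be expanding. We show, using local dilations and averaging over many scales, that the resulting error tends to zero as $R\to\infty$.

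To handle loops as well, we put $p$ in a cell that is far smaller than the others. The outcome is the following theorem.

\begin{Thm}\label{tech}
Let $n\geq 2$ and $N\geq 1$. There exist a smooth Riemannian metric $g$ on $S^n$, a point $p$, and nonempty closed sets $D_0,\dots,D_{n+1}$ with the following properties.

\noindent (a) The diameter of $g$ is less than $\frac72$.

\noindent (b) The distance between $D_i$ and $D_k$ is at least $\sqrt2$ for $i\neq k$.

\noindent (c) Let a geodesic net have at most $N$ edges and length at most $\sqrt2(n+2)$, and let all its vertices not located at $p$ be balanced. Then it meets every $D_i$.
\end{Thm}

\begin{Pf}{Proof of Theorems \ref{main} and \ref{nets}}
A periodic geodesic, or a geodesic loop at $p$, is a net with one edge whose only vertex is balanced or located at $p$. If its length were less than $\sqrt2(n+2)$, it would meet all the sets $D_i$ by (c). This is impossible by (b). So its length is at least $\sqrt2(n+2)$, which exceeds $\frac25(n+2)d$ by (a).

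By (b), the open $\frac{\sqrt2}{2}$-neighbourhoods of the sets $D_i$ are disjoint. A connected net that meets all the $D_i$ has length at least $\frac{\sqrt2}2$ in each of these neighbourhoods. So by (c) every stationary net with at most $N$ edges has length at least $\frac{\sqrt2}2(n+2)>\frac15(n+2)d$.
\end{Pf}

\begin{Pf}{Proof of Theorem \ref{loopspace}}
If (1) fails, there are non-minimizing geodesics of length at most $L$ from $p$ to points that converge to $p$. Their lengths are at least the injectivity radius at $p$. A subsequence converges to a nonconstant geodesic loop at $p$ of length at most $L$, contrary to Theorem~\ref{main}.

The energy on $\Omega_pS^n$ has no critical value in $(0,L^2]$. By Morse theory ([M]), every map of a sphere into $\Omega_p^LS^n$ is therefore null-homotopic. Since $\pi_{n-1}(\Omega_pS^n)=\pi_n(S^n)\neq 0$, this proves (2).
\end{Pf}

\section{Proof of Theorem \ref{tech}}

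The metric depends on three parameters, chosen in the following order: $R$ is large, $\epsilon>0$ is small in terms of $R$, and $\delta>0$ is small in terms of $R$ and $\epsilon$. The letters $C$ and $c$ denote positive constants that depend only on $n$ and $N$. The indices $i,j,k$ run over $0,\dots,n+1$.

Let $E=\{u\in\mathbb R^{n+2}:\sum u_k=0\}$, and let $S$ be the unit sphere of $E$, with its round metric $\gr$. We write $|\cdot|$ for the Euclidean norm and $\pi_u$ for the orthogonal projection of $E$ onto $T_uS=u^\perp$. Define $a_k\in E$ by $\langle a_k,u\rangle=u_k$. Then $|a_k|<1$, and for $i\neq k$ we have $|a_i-a_k|=\sqrt2$ and $\langle a_i-a_k,a_i\rangle=1$.

Put $h(u)=\max_k u_k$, so that $c\leq h\leq 1$ on $S$. The set $P=\{h\leq1\}$ is a simplex. We identify $S$ with $\partial P$ by the bi-Lipschitz map $v(u)=u/h(u)$. The barycentric coordinates on $P$ are
$$x_k=\frac{1-v_k}{n+2},$$
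and its facets are $F_i=\{x_i=0\}$. Let $b_i$ be the barycenter of $F_i$. Let $w_j$ be the vertex at which $x_j=1$; it lies in $F_i$ for every $i\neq j$. On each facet let $\gf=\sum dx_k^2$. Then $c\,\gr\leq\gf\leq C\gr$.

\medskip
\noindent{\bf The metric in the gaps.}
Fix a smooth rotationally invariant probability density $\rho$ on $E$, supported in the ball of radius $\frac12$, and put
$$G(u,t)=\int_E h(u+\delta t\zeta)\rho(\zeta)\,d\zeta,\qquad H(u)=G(u,|u|).$$
The function $G$ is convex, even in $t$, and smooth for $t>0$. In particular it is nondecreasing in $t\geq0$. Hence $H$ is convex, positively homogeneous of degree one, and smooth away from $0$. On $S$ we have $|H-h|\leq\delta$ and
\begin{equation}\label{grad}
\nabla H(u)=\sum_k y_k(u)a_k+\kappa(u)u,\qquad |\kappa|\leq\delta .
\end{equation}
Here $\kappa=\partial_tG(u,1)$, and $y_k(u)$ is the $\rho$-measure of the set of those $\zeta$ for which the largest coordinate of $u+\delta\zeta$ is the $k$th one. The functions $y_k$ are smooth and nonnegative, $\sum y_k=1$, and $|dy_k|\leq C/\delta$.

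Call $k$ {\it active} at $u\in S$ if $u_k\geq h(u)-\delta$. If $k$ is not active at $u$, then $y_k$ vanishes near $u$. If $i$ is the only active index at $u$, then $H$ is the linear function $u_i$ near $u$.

Let $A$ be the Hessian of $H$ at $u\in S$. It is a nonnegative symmetric operator, and $Au=0$. We will need the following estimate for $z\in\partial P$ and $\xi\in T_uS$:
\begin{equation}\label{Az}
|\langle z,A\xi\rangle|\leq C|\xi|\quad\mbox{if $z\in F_k$ for every $k$ active at $u$.}
\end{equation}
To prove it, differentiate (\ref{grad}) and use $A\xi\perp u$ to get
$$\langle z,A\xi\rangle=\sum_k dy_k(\xi)\bigl(z_k-\langle z,u\rangle u_k\bigr)+\kappa\langle z,\xi\rangle .$$
Only active indices contribute to the sum. For each of them the bracket differs from $1-\langle z,u\rangle h(u)$ by at most $C\delta$. Since $\sum dy_k=0$ and $|dy_k|\leq C/\delta$, (\ref{Az}) follows.

Define $\iota:S\longrightarrow E$ by $\iota(u)=Ru+\nabla H(u)$. Its differential is $R+A$, which maps $T_uS$ isomorphically onto itself. So $\iota$ is an immersion with unit normal $u$. Its image is the set of points at distance $R$ from the convex body $K$ whose support function is $H$. Let
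$$g_0(\xi,\xi)=|(R+A)\xi|^2\geq R^2|\xi|^2$$
be the induced metric on $S$.

\medskip
\noindent{\bf The metric in the cells.}
On the interior of $F_i$ consider the normalized harmonic mean
$$\mu=(n+1)^2\Big/\sum_{k\neq i}x_k^{-1}.$$
It is concave in $x$ and tends to $0$ at $\partial F_i$. Also $0<\mu\leq 1=\mu(b_i)$ and $|d\mu|\leq C$.

Put $\sigma=\frac1{100}$, $\sigma_0=\epsilon$, and $\sigma_i=\sigma$ for $i\geq1$. Define the {\it cells} and the point $p$ by
$$D_i=\{\mu\geq(\sigma_i/2R)^2\}\subset F_i,\qquad p=b_0 .$$
Take $\delta$ so small that $i$ is the only active index at every point within round distance $\delta$ of $D_i$. Near $D_i$ we then have $A=0$, $\iota=a_i+Ru$ and $g_0=R^2\gr$.

Fix a smooth nondecreasing function $\beta$ on $(0,\infty)$ such that $\beta(t)=t$ for $t\leq\frac12$, $\beta(t)=1$ for $t\geq2$, and $t\beta'(t)\leq\beta(t)$ for all $t$. Define a smooth function $\lambda$ on $S$ by
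$$\lambda=R\,\beta\Bigl(\frac{\sigma_i}{R\sqrt\mu}\Bigr)\ \mbox{ on }D_i,\qquad \lambda=R\ \mbox{ outside the cells.}$$
On $D_i$ we have $\sigma_i\leq\lambda\leq\sigma_i/\sqrt\mu$, and $\lambda=\sigma_i/\sqrt\mu$ wherever $\lambda\leq R/2$. In particular $\lambda(p)=\epsilon$.

Choose a smooth function $\tau$ with values in $[0,1]$ such that $\tau=1$ on $(0,\sqrt R]$, $\tau=0$ on $[R^{3/4},\infty)$, and $|t\tau'(t)|\leq C/\log R$. Our metric is
$$g=\lambda^2\bigl((1-\tau(\lambda))\gr+\tau(\lambda)\gf\bigr)\ \mbox{ on the cells},\qquad g=g_0\ \mbox{ elsewhere.}$$
It is smooth, and $g\leq g_0$ when $R$ is large. We write $\|\cdot\|$ for its norm. Note that
\begin{equation}\label{comp}
\lambda|\xi|\leq C\|\xi\|\ \mbox{ everywhere},\qquad \|\xi\|\leq C\lambda|\xi|\ \mbox{ on the cells.}
\end{equation}

\begin{Lem}\label{ab}
If $R$ is large, then $g$ has properties (a) and (b).
\end{Lem}

\begin{Pf}{Proof}
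A curve from one cell to another contains an arc that joins two different cells $D_i$, $D_k$ and whose interior avoids all the cells. On this arc $g=g_0$. The function $\langle a_i-a_k,\iota\rangle$ is at least $1$ on $D_i$ and at most $-1$ on $D_k$, and it is $\sqrt2$-Lipschitz for $g_0$. This proves (b).

Let $x\in F_i$, and put $x^t=(1-t)x+tb_i$ for $0<t\leq 1$. By concavity, $\mu(x^t)\geq t$. Hence every point of $F_i$ is within round distance $C/R^2$ of $D_i$. If $x\in D_i$, the segment $x^t$ stays in $D_i$. Along it $\lambda\leq\sigma/\sqrt t$, and so $\tau(\lambda)=1$ for $t\geq1/R$. Its $\gf$-length is at most $1$, so its $g$-length is at most $2\sigma+C/\sqrt R$. Thus each cell has diameter at most $4\sigma+C/\sqrt R$.

Next, if $|\iota(u)-\iota(u')|\leq2$, then
\begin{equation}\label{chord}
\operatorname{dist}_g(u,u')\leq\frac R{R-1}\,|\iota(u)-\iota(u')|.
\end{equation}
Indeed, the map $(r,u)\mapsto ru+\nabla H(u)$ is a diffeomorphism from $(0,\infty)\times S$ onto $E\setminus K$, and $r$ is the distance to $K$. On the chord from $\iota(u)$ to $\iota(u')$ we have $R-1\leq r\leq R$. Project the chord to $S$, and use $|(R+A)\xi|\leq\frac Rr|(r+A)\xi|$ and $g\leq g_0$. This gives (\ref{chord}).

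Given $u\in S$, put $q=\sum y_k(u)a_k$. Since
$$\sum_k y_k|q-a_k|^2=\sum_k y_k|a_k|^2-|q|^2<1,$$
there is an active index $i$ with $|q-a_i|<1$. As $x_i(u)\leq C\delta$, there is $u'\in D_i$ with $|u-u'|\leq C/R^2$. By (\ref{grad}), $|\iota(u)-\iota(u')|\leq1+C/R$. So, by (\ref{chord}), every point is within distance $1+C/R$ of a cell.

Similarly, choosing points of $D_i$ and $D_k$ near a point of $F_i\cap F_k$, we see that any two cells are at distance at most $\sqrt2+C/R$. Therefore the diameter is at most $2+\sqrt2+8\sigma+C/\sqrt R$, which is less than $\frac72$ for large $R$.
\end{Pf}

\noindent{\bf The dilations.}
For $z\in\partial P$ define a smooth vector field $X_z$ on $S$ by
$$d\iota(X_z)=-R\,H(u)\,\pi_uz .$$
On $D_i$ this says that $X_z=-u_i\pi_uz$, and a direct computation gives $dv(X_z)=z_iv-z$. So if $z\in F_i$, then on $D_i$ the field $X_z$ is the dilation $v-z$ of the flat facet. Since $\pi_uz=\pi_u(z-v(u))$, we have everywhere
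\begin{equation}\label{size}
\|X_z\|\leq C\lambda\,|z-v(u)|.
\end{equation}
Put $Q_z(\xi)=g(\nabla_\xi X_z,\xi)=\frac12(\mathcal L_{X_z}g)(\xi,\xi)$.

\begin{Lem}\label{strain}
Let $z\in\partial P$, $u\in S$, $\xi\in T_uS$ and $\|\xi\|=1$. If $u$ lies in a cell $D_i$, assume that $z\in F_i$. Then the following hold for large $R$.

\noindent (1) $Q_z(\xi)\geq-C\lambda|\xi|$. If $\lambda(u)\leq\sqrt R$, then $Q_z(\xi)\geq\frac14$.

\noindent (2) If $z\in F_k$ for every $k$ active at $u$, and $|z-v(u)|\leq\frac1{16}$, then $Q_z(\xi)\geq c\lambda^2|\xi|^2$.

\noindent (3) If $u\in D_i$, $\lambda(u)\leq R/2$ and $z=b_i$, then $Q_z(\xi)\geq 1/(8\mu)$.
\end{Lem}

\begin{Pf}{Proof}
Differentiating $-RH\pi_uz$ in $E$ and pairing the result with $d\iota(\xi)$, we obtain
\begin{equation}\label{amb}
\tfrac12(\mathcal L_{X_z}g_0)(\xi,\xi)=RH\langle u,z\rangle\langle\xi,(R+A)\xi\rangle-R\,dH(\xi)\langle z,(R+A)\xi\rangle .
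\end{equation}

Suppose first that $u$ is outside the cells. Then $\lambda=R$, and (\ref{amb}) equals $Q_z(\xi)$. We have $|(R+A)\xi|=1$ and $|dH(\xi)|\leq2|\xi|$. So both terms are at most $CR|\xi|$ in absolute value, which gives (1). Under the hypotheses of (2),
$$H\langle u,z\rangle\geq\tfrac{15}{16}-C\delta,\qquad |\langle z,\xi\rangle|=|\langle z-v,\xi\rangle|\leq\tfrac1{16}|\xi| .$$
Together with $A\geq0$ and (\ref{Az}), this gives
$$Q_z(\xi)\geq\bigl(\tfrac{13}{16}-C\delta-C/R\bigr)R^2|\xi|^2,$$
which proves (2) in this case.

Now let $u\in D_i$. Since $X_z$ is a dilation of $F_i$, we have $\frac12\mathcal L_{X_z}\gf=\gf$. By (\ref{amb}),
$$\tfrac12(\mathcal L_{X_z}\gr)(\xi,\xi)=u_i\langle u,z\rangle|\xi|^2-\xi_i\langle z,\xi\rangle .$$
This is always at least $-C|\xi|^2$. It is at least $\frac78|\xi|^2$ if $|z-v|\leq\frac1{16}$. By the definition of $g$,
$$Q_z(\xi)=I+B\cdot X_z(\log\lambda),$$
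where
\begin{align*}
I&=\tfrac12\lambda^2\bigl((1-\tau)\mathcal L_{X_z}\gr+\tau\,\mathcal L_{X_z}\gf\bigr)(\xi,\xi),\\
B&=1+\tfrac12\lambda^3\tau'(\lambda)(\gf-\gr)(\xi,\xi).
\end{align*}
Thus $I\geq-C$ always, $I=1$ if $\lambda\leq\sqrt R$, and $I\geq\frac78$ under the hypotheses of (2). Also $|B-1|\leq C/\log R$, so $\frac12\leq B\leq\frac98$.

By the choice of $\beta$, we have $X_z(\log\lambda)=-\theta X_z(\log\mu)$ with $0\leq\theta\leq\frac12$, and $\theta=\frac12$ where $\lambda\leq R/2$. Since $X_z(x_k)=x_k-x_k(z)$,
$$X_z(\log\mu)=1-\frac{\sum_{k\neq i}x_k(z)\,x_k^{-2}}{\sum_{k\neq i}x_k^{-1}}\leq1 .$$
Hence $Q_z(\xi)\geq I-\frac9{16}$. In view of (\ref{comp}), this proves (1) and (2).

If $z=b_i$, the Cauchy--Schwarz inequality gives $X_z(\log\mu)\leq1-1/\mu$. Under the hypotheses of (3) it follows that $Q_z(\xi)\geq I+\frac14(1/\mu-1)$. If $\lambda\leq\sqrt R$, then $I=1$. Otherwise $I\geq-C$ and $1/\mu\geq R$. In both cases (3) follows.
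\end{Pf}

\noindent{\bf Short nets meet all the cells.}
Let $\gamma:\Gamma\longrightarrow S$ be a net as in (c), and suppose that it misses a cell $D_j$. We will derive a contradiction.

All integrals below are taken over subsets of $\Gamma$, with respect to $g$-arclength $s$. The total length is at most $\sqrt2(n+2)\leq C$. The {\it round length} of a subset of $\Gamma$ is the integral of $|\gamma'|$ over it. For $T>0$ put
$$\ell(T)=\int_{\{\lambda>T\}}|\gamma'|\,ds,\qquad \mathcal E(T)=\int_{\{\lambda>T\}}\lambda^2|\gamma'|^2\,ds .$$

\begin{Lem}\label{local}
There is $\eta=\eta(n)>0$ with the following property. If $\epsilon<T\leq\sqrt R$ and $\ell(T)\leq\eta$, then $\lambda\leq T$ at some point of $\Gamma$, and
$$\mathcal E(T)\leq CT\,\ell(T).$$
\end{Lem}

\begin{Pf}{Proof}
Let $U$ be a component of $\{\lambda>T\}\subset\Gamma$, and let $\ell_U\leq\eta$ be its round length. Since $\lambda(p)<T$, all vertices in $U$ are balanced. Let $J$ be the set of indices that are active at some point of $\gamma(\overline U)$, and fix $u^*\in\gamma(U)$. For $k\in J$ we have $x_k(u^*)\leq C(\ell_U+\delta)$. If $\eta$ and $\delta$ are small, the sum of these coordinates is at most $\frac12$.

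Replace these coordinates of $v(u^*)$ by zero, and rescale the others so that their sum is $1$. We obtain a point $z\in\bigcap_{k\in J}F_k$ such that
\begin{equation}\label{near}
|z-v|\leq C(\ell_U+\delta)\leq\tfrac1{16}\quad\mbox{on }\gamma(\overline U).
\end{equation}
By Lemma~\ref{strain}(2), $Q_z(\gamma')\geq c\lambda^2|\gamma'|^2>0$ on $U$. By (\ref{fv}), it follows that $U\neq\Gamma$. This proves the first assertion.

So $U$ has at least one end, and it has at most $2N$ ends. At each end $\lambda=T<R$, so each end lies in a cell. We claim that $\delta$ can be omitted from (\ref{near}). If $J$ has only one element, then $z=v(u^*)$, and the claim is clear. Otherwise $\gamma(\overline U)$ leaves the round $\delta$-neighbourhood of a cell that it meets, and so $\delta\leq\ell_U$.

By (\ref{size}), we now have $\|X_z\|\leq CT\ell_U$ at the ends of $U$. Integrating (\ref{fv}) over $U$ gives $\int_U\lambda^2|\gamma'|^2\,ds\leq CT\ell_U$. It remains to sum over all the components.
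\end{Pf}

\noindent{\bf Step 1. The energy $\mathcal E(\sqrt R)$ is small.}
By (\ref{comp}),
$$\ell(T)\leq C\int_{\{\lambda>T\}}\frac{ds}\lambda\leq\frac CT.$$
Hence there is $T_0=T_0(n,N)\geq1$ such that Lemma~\ref{local} applies to every $T\in[T_0,\sqrt R]$. By Fubini's theorem,
$$\int_{T_0}^{\sqrt R}\mathcal E(T)\,\frac{dT}T\leq C\int_{T_0}^{\sqrt R}\int_{\{\lambda>T\}}\frac{ds}\lambda\,dT\leq C\len(\Gamma)\leq C.$$
Since $\mathcal E$ is nonincreasing, for large $R$ we get
\begin{equation}\label{step1}
\mathcal E(\sqrt R)\leq C/\log R .
\end{equation}

\medskip
\noindent{\bf Step 2. The part of the net where $\lambda\geq\sigma$ has small round length.}
Take $z=w_j$. The net misses $D_j$, and $w_j\in F_i$ for all $i\neq j$. So Lemma~\ref{strain}(1) applies along the whole net. By (\ref{size}), $\|X_z(p)\|\leq C\epsilon$. Integrating (\ref{fv}) over $\Gamma$, and using the Cauchy--Schwarz inequality and (\ref{step1}), we obtain
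$$\tfrac14\len\{\lambda\leq\sqrt R\}\leq C\epsilon+C\int_{\{\lambda>\sqrt R\}}\lambda|\gamma'|\,ds\leq\frac C{\sqrt{\log R}} .$$
Therefore, by (\ref{comp}), for large $R$
\begin{equation}\label{step2}
\int_{\{\lambda\geq\sigma\}}|\gamma'|\,ds\leq\frac C\sigma\len\{\lambda\leq\sqrt R\}+\ell(\sqrt R)\leq\frac\eta2 .
\end{equation}

If we had taken $\sigma_0=\sigma$, then $\lambda\geq\sigma$ would hold everywhere. For a stationary net, (\ref{step2}) and the proof of Lemma~\ref{local} would then already give a contradiction. The remaining steps deal with the very small cell $D_0$, which is needed for loops.

\medskip
\noindent{\bf Step 3. The energy $\mathcal E(\sqrt\epsilon)$ is small.}
Let $\chi=\max\{0,1-\operatorname{dist}_g(\cdot,D_0)\}$. By (b), this function vanishes on the other cells. Apply (\ref{fv}) to the Lipschitz field $\chi X_p$, which vanishes at $p=b_0$.

Where $\chi>0$, Lemma~\ref{strain}(1) gives $Q_p(\gamma')\geq-C$. The term containing the derivative of $\chi$ is at most $CR$ in absolute value, by (\ref{size}). Let $W\subset\Gamma$ be the part of the net that lies in $D_0\cap\{\lambda\leq R/2\}$. By Lemma~\ref{strain}(3),
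$$\int_W\frac{\lambda^2}{\epsilon^2}\,ds=\int_W\frac{ds}\mu\leq CR .$$
The set $\{\sqrt\epsilon<\lambda<\sigma\}$ is contained in $W$. Its round length is therefore at most
$$C\epsilon^{-3/2}\int_W\lambda^2\,ds\leq CR\sqrt\epsilon\leq\frac\eta2,$$
if $\epsilon$ is small. Together with (\ref{step2}), this gives $\ell(\sqrt\epsilon)\leq\eta$. By Lemma~\ref{local}, the net contains a point of $D_0$ at which $\lambda\leq\sqrt\epsilon$, and
\begin{equation}\label{step3}
\mathcal E(\sqrt\epsilon)\leq C\sqrt\epsilon .
\end{equation}

\medskip
\noindent{\bf Step 4. The net meets a cell other than $D_0$.}
Suppose that it does not. Then we can use $X_p$ without a cutoff. Parts (1) and (3) of Lemma~\ref{strain} give
\begin{equation}\label{step4}
\int_W\frac{ds}\mu\leq C\len(\Gamma\setminus W)\leq C .
\end{equation}
The left-hand side is positive, so $W\neq\Gamma$. Hence $W$ contains an arc along which $\lambda$ runs from a value at most $\sqrt\epsilon$ up to $R/2$. On this arc $\lambda=\epsilon/\sqrt\mu$, so
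$$|\lambda'|=\frac{\lambda|\mu'|}{2\mu}\leq\frac{C\lambda|\gamma'|}\mu\leq\frac C\mu .$$
Thus $\int_Wds/\mu\geq cR$. This contradicts (\ref{step4}) if $R$ is large.

All the lower bounds that we have imposed on $R$ depend only on $n$ and $N$. We now fix $R$.

\medskip
\noindent{\bf Step 5. The net cannot turn back.}
By Steps 3 and 4, the net meets both $D_0$ and some $D_i$ with $i\geq1$. Let $\varphi=\langle a_i-a_0,\iota\rangle$. Then $\varphi\leq-1$ on $D_0$ and $\varphi\geq1$ on $D_i$. Fix a bounded smooth nondecreasing function $f$ that vanishes on $(-\infty,-\frac34]$ and has $f'=1$ on $[-\frac12,\frac12]$. Let $Y$ be $f(\varphi)$ times the $g_0$-gradient of $\varphi$. The field $Y$ vanishes near $D_0$.

Outside the cells $g=g_0$, and
\begin{align*}
g(\nabla_{\gamma'}Y,\gamma')&=f'(\varphi)\varphi'^2-f(\varphi)\langle a_i-a_0,u\rangle\langle\gamma',(R+A)\gamma'\rangle\\
&\geq f'(\varphi)\varphi'^2-C|\gamma'| .
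\end{align*}
The integral of $|\gamma'|$ over this part of the net is at most $C\mathcal E(\sqrt\epsilon)^{1/2}$.

Near the cells $D_k$ with $k\geq1$, none of $g$, $\varphi$, $Y$ depends on $\epsilon$ or $\delta$. So on these cells both $|g(\nabla_{\gamma'}Y,\gamma')|$ and $f'(\varphi)\varphi'^2$ are bounded by a constant $C_R$ that depends only on $n$ and $R$. By (\ref{comp}), the length of the part of the net that lies in these cells is at most $C\mathcal E(\sqrt\epsilon)$.

Integrating (\ref{fv}) for the field $Y$ over $\Gamma$, and using (\ref{step3}), we conclude that
$$\int_\Gamma f'(\varphi)\varphi'^2\,ds\leq C\epsilon^{1/4}+CC_R\,\epsilon^{1/2}.$$
On the other hand, $\Gamma$ is connected. So it contains an arc along which $\varphi$ stays in $[-\frac12,\frac12]$ and runs from one endpoint of this interval to the other. By the Cauchy--Schwarz inequality, the integral on the left is at least $1/(\sqrt2(n+2))$. This is a contradiction once $\epsilon$ is small enough in terms of $n$, $N$ and $R$.

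Therefore the net meets every cell. This proves (c), and Lemma~\ref{ab} completes the proof of Theorem~\ref{tech}. \hfill$\Box$

\begin{thebibliography}{BCK}

\bibitem[BCK]{BCK} F. Balacheff, C. B. Croke, M. G. Katz, A Zoll counterexample to a geodesic length conjecture, Geom. Funct. Anal. 19 (2009), 1--10.

\bibitem[BB]{BB} D. Bezdek, K. Bezdek, Shortest billiard trajectories, Geom. Dedicata 141 (2009), 197--206.

\bibitem[BO]{BO} R. L. Bishop, B. O'Neill, Manifolds of negative curvature, Trans. Amer. Math. Soc. 145 (1969), 1--49.

\bibitem[Cr]{Cr} C. B. Croke, Area and the length of the shortest closed geodesic, J. Differential Geom. 27 (1988), 1--21.

\bibitem[FK]{FK} S. Frankel, M. Katz, The Morse landscape of a Riemannian disk, Ann. Inst. Fourier 43 (1993), 503--507.

\bibitem[G]{G} M. Gromov, Filling Riemannian manifolds, J. Differential Geom. 18 (1983), 1--147.

\bibitem[L]{L} Y. Liokumovich, Spheres of small diameter with long sweep-outs, Proc. Amer. Math. Soc. 141 (2013), 309--312.

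\bibitem[M]{M} J. Milnor, Morse theory, Ann. of Math. Studies 51, Princeton University Press, 1963.

\bibitem[NR1]{NR1} A. Nabutovsky, R. Rotman, The length of the shortest closed geodesic on a $2$-dimensional sphere, Int. Math. Res. Not. 2002, no. 23, 1211--1222.

\bibitem[NR2]{NR2} A. Nabutovsky, R. Rotman, Upper bounds on the length of a shortest closed geodesic and quantitative Hurewicz theorem, J. Eur. Math. Soc. 5 (2003), 203--244.

\bibitem[NR3]{NR3} A. Nabutovsky, R. Rotman, Length of geodesics and quantitative Morse theory on loop spaces, Geom. Funct. Anal. 23 (2013), 367--414.

\bibitem[Ra]{Ra} H.-B. Rademacher, Upper bounds for the critical values of homology classes of loops, arXiv:2203.14051.

\bibitem[Ro]{Ro} M. Romney, Conformal Grushin spaces, Conform. Geom. Dyn. 20 (2016), 97--115.

\bibitem[R1]{R1} R. Rotman, The length of a shortest geodesic net on a closed Riemannian manifold, Topology 46 (2007), 343--356.

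\bibitem[R2]{R2} R. Rotman, The length of a shortest geodesic loop at a point, J. Differential Geom. 78 (2008), 497--519.

\bibitem[R3]{R3} R. Rotman, Positive Ricci curvature and the length of a shortest periodic geodesic, arXiv:2203.09492.

\bibitem[S]{S} S. Sabourau, Filling radius and short closed geodesics of the $2$-sphere, Bull. Soc. Math. France 132 (2004), 105--136.

\bibitem[WZ]{WZ} N. Wu, Z. Zhu, Length of a shortest closed geodesic in manifolds of dimension four, arXiv:1702.07033.

\end{thebibliography}
\end{document}
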